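\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem*{theorema}{Theorem A (Large Deviation Principle)}
\newtheorem*{theoremb}{Theorem B (LDP for H\'enon attractors)}
\newtheorem*{theoremc}{Theorem C (Uniqueness of the minimizer)}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[LDP for H\'enon attractors]{Large deviation principle\\ for H\'enon attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the full (level-2) large deviation principle, with respect to area, for transitive homoclinic attractors of mildly dissipative $C^\infty$ diffeomorphisms of the plane. Initial points range over relatively compact open subsets of an invariant open set which contains every orbit accumulating on the whole attractor. The rate function is the lower semi-continuous regularization of Lyapunov exponent minus entropy. Nothing is assumed on tangencies or on the existence of an SRB measure. The theorem applies to H\'enon maps with Jacobian smaller than $1/4$ in modulus, and for the Benedicks--Carleson attractors the rate function vanishes only at the SRB measure. The proof combines plane topology, Yomdin's theory and a Markov-type inequality for iterates.
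\end{abstract}

\section{Introduction}

The H\'enon map
$$f_{a,b}(x,y)=(1-ax^2+y,\ bx),\qquad 0<|b|<1,$$
folds the plane and contracts area. Benedicks and Carleson \cite{BC} found a positive measure set of parameters, with $a$ near $2$ and $b>0$ small, for which the closure $\Lambda$ of the unstable manifold of a fixed saddle contains a dense orbit and attracts an open set. Typical orbits of these maps are well understood. The set $\Lambda$ is the support of a Sina{\u\i}--Ruelle--Bowen (SRB) measure \cite{BY93}, and the empirical measures
$$\delta_x^n=\frac1n\sum_{j=0}^{n-1}\delta_{f^jx}$$
converge to it for almost every $x$ in the basin of $\Lambda$ \cite{BV}.

This paper is about the orbits which are not typical. The large deviation principle (LDP) asks for the exact exponential rate of the area of the set of $x$ for which $\delta_x^n$ is near a prescribed measure. The following is known.

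\begin{itemize}
\item[(a)] (uniform hyperbolicity) The LDP holds for Axiom A attractors \cite{Kif,OP,You}. The rate is the sum of the positive Lyapunov exponents minus the entropy.
\item[(b)] (dimension one) After the case of Benedicks--Carleson quadratic maps \cite{CT}, Chung, Rivera-Letelier and Takahasi \cite{CRT} proved the LDP for every topologically exact smooth interval map with non-flat critical points. Takahasi \cite{Tak} proved it for the digits of the backward continued fraction, whose map has a neutral fixed point. It can fail for non-transitive bimodal maps \cite{TT}.
\item[(c)] (H\'enon attractors) For the Benedicks--Carleson parameters, Birkhoff averages of H\"older functions satisfy a local LDP with respect to the SRB measure, valid in a small interval around the mean \cite{MN,RY}. The proofs use the tower of \cite{BY00}.
\end{itemize}

The results in (b) rest on the order structure of the interval. In the plane a long curve can contract, and tangencies between stable and unstable manifolds take the place of a finite critical set. To our knowledge, no full LDP was known for a non-hyperbolic H\'enon attractor. We prove one under qualitative assumptions only.

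Let $f$ be a $C^\infty$ diffeomorphism of $\mathbb R^2$, and $\D$ a closed topological disc with $f(\D)\subset\operatorname{int}\D$ and $|\det Df|<1$ on $\D$. We assume the following.
\begin{itemize}
\item[(H1)] There is a fixed saddle $p\in\D$, and each of the two branches of $W^u(p)$ has a transverse intersection with $W^s(p)$.
\item[(H2)] The set $\Lambda=\overline{W^u(p)}$ contains a dense forward orbit.
\item[(H3)] For every ergodic measure on $\Lambda$ and almost every $x$, neither branch of the stable manifold $W^s(x)$ is contained in $\D$.
\end{itemize}
By (H2) there is no sink in $\Lambda$. So every ergodic measure $\nu$ on $\Lambda$ has one negative Lyapunov exponent and one exponent $\chi(\nu)\geq0$, and Pesin's stable manifolds are curves. Condition (H3) is the \emph{mild dissipation} of Crovisier and Pujals \cite{CP,CPT}.

Let $\mathcal M$ be the space of Borel probability measures on $\D$ with the weak* topology, and $\mathcal E$ the set of non-atomic ergodic measures on $\Lambda$. Write $h(\nu)$ for the entropy and $F(\nu)=h(\nu)-\chi(\nu)$. Define $I\colon\mathcal M\to[0,\infty]$ by
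$$I(\mu)=-\inf_{\mathcal G\ni\mu}\ \sup\{F(\nu)\colon\nu\in\mathcal E\cap\mathcal G\},$$
where $\mathcal G$ runs over open sets and $\sup\emptyset=-\infty$. This function is lower semi-continuous.

We next specify the initial points. A compact set is \emph{attracted} if its iterates approach $\Lambda$ uniformly. A \emph{polygon} is a closed Jordan domain bounded by finitely many arcs, which lie alternately in $W^s(p)$ and $W^u(p)$ and meet transversally. The \emph{core} $\mathcal O$ is the union of the interiors of the polygons that have an attracted neighborhood. If $\Lambda$ is a topological attractor, every polygon qualifies. In all cases $\mathcal O$ is open, invariant and meets $\Lambda$ (Sect.~\ref{cuts}), so it contains every point whose $\omega$-limit set is $\Lambda$. We denote area by $\lambda$.

\begin{theorema}
Assume {\rm(H1)--(H3)}. Then $I$ is convex. Let $V\subset\D$ be an open set which meets $W^s(p)$ and whose closure lies in $\mathcal O$. For every open $\mathcal G\subset\mathcal M$ and every closed $\mathcal K\subset\mathcal M$,
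\begin{align}
\liminf_{n\to\infty}\frac1n\log\lambda\{x\in V\colon\delta_x^n\in\mathcal G\}&\geq-\inf_{\mathcal G}I,\label{low}\\
\limsup_{n\to\infty}\frac1n\log\lambda\{x\in V\colon\delta_x^n\in\mathcal K\}&\leq-\inf_{\mathcal K}I.\label{up}
\end{align}
\end{theorema}

The rate function does not depend on $V$. The lower bound holds for every open $V\subset\D$ which meets $W^s(p)$. The upper bound uses the core, and we do not know whether it extends to the whole trapping disc.

For the H\'enon family (H3) is automatic when $|b|<1/4$. Given a continuous $\varphi\colon\D\to\mathbb R$, let $c_\varphi$ and $d_\varphi$ be the infimum and supremum of $\int\varphi\,d\nu$ over $\nu\in\mathcal E$, and put
$$I_\varphi(\alpha)=-\lim_{\epsilon\to0}\sup\left\{F(\nu)\colon\nu\in\mathcal E,\ \left|\int\varphi\,d\nu-\alpha\right|<\epsilon\right\}.$$

\begin{theoremb}
Let $0<|b|<1/4$. Suppose that $f=f_{a,b}$ maps a closed disc $\D$ into its interior and satisfies {\rm(H1)} and {\rm(H2)}. Then the conclusion of Theorem A holds. Moreover, for $V$ as there, every continuous $\varphi$ and every non-degenerate interval $J$ which meets $(c_\varphi,d_\varphi)$,
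$$\lim_{n\to\infty}\frac1n\log\lambda\left\{x\in V\colon\frac1n\sum_{j=0}^{n-1}\varphi(f^jx)\in J\right\}=-\inf_JI_\varphi.$$
\end{theoremb}

To decide which of these rates are negative one has to find the zeros of the rate function, called \emph{minimizers}. Takahasi \cite{Tak} asks for which systems the minimizer is unique, and relates the question to the strength of hyperbolicity. Here $I$ vanishes at every limit of measures in $\mathcal E$ whose exponents tend to $0$, so the answer may depend on the map. We settle it for the Benedicks--Carleson parameters, by which we mean those of \cite{BC} treated in \cite{BY93,BY00,BV}.

\begin{theoremc}
For the Benedicks--Carleson parameters the hypotheses of Theorem B hold, and the core has full area in the basin of $\Lambda$. Moreover, $I(\mu)=0$ if and only if $\mu$ is the SRB measure.
\end{theoremc}

As in \cite{CRT,Tak}, we obtain the upper bound by turning a set of initial points into a horseshoe whose free energy accounts for the area of the set. The construction of the horseshoe has three ingredients. First, a continuum which is never cut by $W^s(p)$ is small most of the time. Second, iterates of a smooth chart which is small most of the time obey a Markov-type inequality, which replaces distortion estimates. Third, a Yomdin chart can be stretched backward until it reaches $W^u(p)$, and then forward until it reaches $W^s(p)$, with little loss of area.

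Several ideas come from earlier work. Cutting the disc along stable manifolds is due to Crovisier and Pujals \cite{CP}, and chains of unstable branches are studied in \cite{CPT}. We use the lifting argument of Brown \cite{Bro}. Polygons, and the play of high smoothness against a Cantor set of leaves, are used by Buzzi, Crovisier and Sarig \cite{BCS}. The Landau--Kolmogorov inequality appears in Burguet's reparametrization lemmas \cite{Bur}.

\section{Proofs of the theorems}

Sect.~\ref{cuts} introduces the geometric objects. In Sect.~\ref{LDP} we prove Theorem A assuming Lemma~\ref{horse}, which provides the horseshoes. That lemma is proved in Sect.~\ref{construction}, with the tools of Sect.~\ref{uncut} and Sect.~\ref{markovsec}. Theorems B and C are proved in Sect.~\ref{minimizers}.

\subsection{Cuts, tubes and strips}\label{cuts}

Put $D=\operatorname{int}\D$, and let $e^{L_0}$ bound $\|Df^{\pm1}\|$ on a convex neighborhood of $\D$. A \emph{continuum} is a non-empty compact connected set. We use the following standard fact of plane topology.
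\begin{itemize}
\item[(P)] If $E$ is a compact subset of a square, then either $E$ contains a continuum joining the left side to the right side, or there is a path from top to bottom avoiding $E$, but not both.
\end{itemize}
The set $\Omega=\bigcap_{n\geq0}f^n(\D)\supset\Lambda$ has zero area, and it contains the bounded complementary components of each of its compact subsets. So none of these subsets separates the plane. By Janiszewski's theorem, the intersection of two continua in $\Omega$ is connected. From (H2) we obtain:
\begin{itemize}
\item[(T)] if a closed set $P$ satisfies $f^k(P)\subset P$ and has a point of $\Lambda$ in its interior, then $\Lambda\subset P\cup f(P)\cup\dots\cup f^{k-1}(P)$.
\end{itemize}

Call $x\in\Lambda$ \emph{regular} if it has a Pesin stable curve $W^s(x)$ and neither branch of this curve lies in $\D$. Regular points have full measure for every invariant measure on $\Lambda$. A \emph{cut} is a compact arc in the stable manifold of a regular point, with its endpoints on $\partial\D$ and all other points in $D$. We write $\gamma(x)$ for the cut through a regular point $x$. Two cuts coincide or are disjoint in $D$, and the diameter of a cut tends to $0$ under iteration.

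A cut $\gamma$ has two \emph{sides}, the components of $\D\setminus\gamma$. It \emph{separates} a set if the set meets both sides. We have:
\begin{itemize}
\item[(S)] if $\gamma$ separates $\{f^kx,f^ky\}$, where $x,y\in\D$, then some cut contained in $f^{-k}(\gamma)$ separates $\{x,y\}$.
\end{itemize}
Indeed, we may move $x$ and $y$ slightly into $D$. The set $f^{-k}(\gamma)\cap D$ separates them in $D$. Since $D$ is simply connected, so does one of its components.

Let $\mathscr S$ be the countable family of cuts contained in $W^s(p)$. A set is \emph{uncut} if no member of $\mathscr S$ separates it. By (S), images of uncut sets are uncut.

Fix a small box $Q=[-1,1]^2\subset f^2(D)$ around $p$, in smooth coordinates $(s,t)$ in which the local unstable and stable manifolds are the horizontal and vertical axes. We require that $\gamma(p)\cap Q$ is the vertical axis and that, for some $\kappa>1$ and all $z\in Q$,
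$$|s(f^{\pm1}z)|^{\pm1}\geq\kappa|s(z)|^{\pm1},\qquad |t(f^{\mp1}z)|^{\pm1}\geq\kappa|t(z)|^{\pm1}$$
off the axes. That is, $f$ expands $s$ and contracts $t$, and $f^{-1}$ does the opposite, by a factor at least $\kappa$. A continuum is \emph{horizontal} if it lies in $Q$ and joins the left side to the right side. The image of a horizontal continuum contains a horizontal continuum.

A continuum is \emph{$\beta$-wide} if it has points on both sides of $\gamma(p)$ at distance at least $\beta$ from $\gamma(p)$. Fix $\beta_0>0$ such that horizontal continua are $3\beta_0$-wide.

For $k\geq0$, $\beta\in(0,1]$ and an interval $J\subset[-1,1]$, we call $f^{-k}([-\beta,\beta]\times J)$ a \emph{stable tube} and $f^k(J\times[-\beta,\beta])$ an \emph{unstable tube}. Every compact arc of $W^s(p)$ or $W^u(p)$ is the central line of arbitrarily thin tubes. A set \emph{traverses} a tube if it contains a continuum in the tube which joins the two sides parallel to the central line.

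\begin{lemma}\label{grow}
Let $\mathscr C$ be one of the following families:
\begin{itemize}
\item[(a)] the continua which traverse a given stable tube;
\item[(b)] the continua in $f(\D)$ which have points on both sides of a given $\gamma\in\mathscr S$, at distance at least a given $\rho>0$ from $\gamma$.
\end{itemize}
Let $U$ be an open set meeting $\Lambda$. There is $k_0$ such that, for all $C\in\mathscr C$ and $k\geq k_0$, the set $f^k(C)$ contains a horizontal continuum and meets $U$.
\end{lemma}
\begin{proof}
In case (a), $f^k(C)$ contains, for large $k$, a horizontal continuum which tends to the horizontal axis uniformly in $C$. The iterates of this axis are dense in $\Lambda$, and the conclusion follows.

In case (b), take a stable tube with central line $\gamma$ which lies within $\rho/2$ of $\gamma$ and whose two ends miss $f(\D)$. If $C$ did not traverse it, (P) would give a path along the tube avoiding $C$. Join this path to the endpoints of $\gamma$ along the ends of the tube, and close it up along $\partial\D$. The resulting loop avoids $C$ but has different winding numbers about two points of $C$, which is absurd. So (a) applies.
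\end{proof}

By (H1), an iterate $f^{m_0}$ has a Smale horseshoe with two branches in $Q$ \cite[Sect.~6.5]{KH}. Hence for each $m$ there are $2^m$ disjoint curvilinear rectangles crossing $Q$ from left to right, the \emph{strips of generation $m$}, with the following properties. Each strip contains two strips of the next generation. Distinct strips of generation $m$ are at distance at least $e^{-c_0m}$, for a constant $c_0$. Finally,
\begin{equation}\label{strip}
\parbox{0.82\textwidth}{if $C$ is a horizontal continuum and $S$ is a strip of generation $m$, then $f^{m_0m}(C)\cap S$ contains a horizontal continuum.}
\end{equation}
By (H1) and the inclination lemma, there is a four-sided polygon $\Delta_1\subset Q$ whose stable sides lie on either side of the vertical axis, and whose unstable sides lie in the lowest and the highest strips of generation $2$.

Every polygon is attracted, because the areas of its iterates tend to $0$ and their boundaries approach $\Lambda$. A smaller polygon of the same kind inside $\Delta_1$ therefore shows that $\mathcal O$ meets both $\Lambda$ and $W^s(p)$.

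\subsection{The large deviation principle}\label{LDP}

We metrize $\mathcal M$ by the Kantorovich distance, whose balls are convex. The lower bound comes from an estimate on curves.

\begin{lemma}\label{lowlem}
Let $\nu\in\mathcal E$, let $\mathcal G$ be a neighborhood of $\nu$, and let $\epsilon>0$. There are open sets $U_1,U_2$ meeting $\Lambda$ and an integer $n_0$ with the following property. If a $C^1$ arc $c\subset\D$ meets $U_1$ and $U_2$, and $n\geq n_0$, then $\{x\in c\colon\delta_x^n\in\mathcal G\}$ has length at least $e^{(F(\nu)-5\epsilon)n}$.
\end{lemma}
\begin{proof}
A stable manifold of positive measure would be that of a periodic point, so every cut has $\nu$-measure zero. Choose $z,z'\in D$ such that $\gamma(x)$ separates $\{z,z'\}$ for a set of $x$ of positive measure. These cuts are linearly ordered by the area of the side containing $z$, and this area has a non-atomic distribution. So almost every one of them has others on both sides, and therefore separates $\Lambda$. Hence there are open discs $U_1,U_2$ with disjoint closures, both meeting $\Lambda$, and a set $E$ of positive measure such that $U_1$ and $U_2$ lie on opposite sides of $\gamma(x)$ for all $x\in E$. Reducing $E$, we may assume that $\delta_x^n\to\nu$ and $\diam f^n(\gamma(x))\to0$ uniformly on $E$.

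Choose $\ell$ such that the continuous function $\psi=\ell^{-1}\log^+\|Df^\ell\|$ satisfies $\int\psi\,d\nu<\chi(\nu)+\epsilon$. We have $\|Df^j(y)\|\leq{\rm const}\cdot\exp\sum_{i<j}\psi(f^iy)$ on $\D$.

Let $\rho>0$ be small and $n$ large. By Katok's entropy formula \cite{Kat}, $E$ contains an $(n,\rho)$-separated set of at least $e^{(h(\nu)-\epsilon)n}$ points. For each of these points $x$ choose $y\in c\cap\gamma(x)$. The cuts shrink uniformly, so a proportion of the points $y$ which is independent of $n$ and $c$ forms an $(n,\rho/2)$-separated set. Also $\delta_y^n\to\nu$ uniformly.

Take a subarc of $c$ of length $e^{-(\chi(\nu)+3\epsilon)n}$ containing $y$. By induction on $j$ and the uniform continuity of $\psi$, its image under $f^j$ has length at most $\rho/5$ for all $j<n$. So the subarcs attached to the separated points are disjoint, and their points have empirical measures in $\mathcal G$.
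\end{proof}

A \emph{horseshoe of time $n$} is a family of $N\geq2$ disjoint compact sets $Y_1,\dots,Y_N\subset\Lambda$ such that $f^n(C\cap Y_i)$ contains a horizontal continuum, for every $i$ and every horizontal continuum $C\subset\Lambda$. With $Y=\bigcup_iY_i$, its \emph{weight} is
$$W=\log N-\log\sup_Y\|Df^n\|.$$

\begin{lemma}\label{measure}
For every such horseshoe there is $\nu\in\mathcal E$ in the closed convex hull of $\{\delta_y^n\colon y\in Y\}$ with $F(\nu)\geq(W-1/2)/n$.
\end{lemma}
\begin{proof}
By compactness, every sequence of symbols is the itinerary under $f^n$ of a point of the horizontal axis. So $f^n$ on $\bigcap_{j\geq0}f^{-jn}(Y)$ has the full shift on $N$ symbols as a factor. By the variational principle it has an ergodic measure of entropy at least $\log N-1/2>0$. The average $\nu$ of the first $n$ images of this measure is ergodic and non-atomic, and $n\chi(\nu)\leq\log\sup_Y\|Df^n\|$.
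\end{proof}

The next lemma is the heart of the paper.

\begin{lemma}\label{horse}
Let $\Delta$ be a polygon with an attracted neighborhood contained in $f(\D)$. Let $V_0\subset\operatorname{int}\Delta$ be compact and let $L,\theta>0$. For all large $n$ and every Borel set $A\subset V_0$ with $\lambda(A)\geq e^{-Ln}$, there is a horseshoe such that:
\begin{itemize}
\item its time $n'$ lies in $[n,(1+\theta)n]$;
\item its weight is at least $\log\lambda(A)-\theta n$;
\item for each of its points $y$, the measure $\delta_y^{n'}$ is within $\theta$ of $\delta_x^n$ for some $x\in A$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem A]
An open set $V$ meeting $W^s(p)$ contains a stable tube, which is smoothly foliated by arcs traversing it. By Lemma~\ref{grow}, a fixed iterate of each of these arcs meets the sets $U_1$ and $U_2$ of Lemma~\ref{lowlem}. That lemma and Fubini's theorem give \eqref{low}.

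For \eqref{up}, cover $\overline V$ by finitely many compact sets, each in the interior of a polygon with an attracted neighborhood. A fixed number of iterations does not affect the rates, so it suffices to treat a set $V_0$ as in Lemma~\ref{horse}. Let $\mathcal B(\mu,\rho)$ be a ball in $\mathcal M$. Apply Lemmas~\ref{horse} and~\ref{measure} to $A=\{x\in V_0\colon\delta_x^n\in\mathcal B(\mu,\rho)\}$, with $L$ large and $\theta$ small. We obtain
$$\limsup_{n\to\infty}\frac1n\log\lambda\{x\in V_0\colon\delta_x^n\in\mathcal B(\mu,\rho)\}\leq\sup\{F(\nu)\colon\nu\in\mathcal E\cap\mathcal B(\mu,2\rho)\}.$$
Covering the compact set $\mathcal K$ by finitely many small balls yields \eqref{up}.

To prove convexity, let $\nu_1,\nu_2\in\mathcal E$ and take $V_0$ whose interior meets $W^s(p)$. By \eqref{low} and Lemma~\ref{horse}, for large $n$ and $i=1,2$ there is a horseshoe $\{Y^i_j\}_j$ of time $n_i\in[n,(1+\theta)n]$ and weight at least $(F(\nu_i)-2\theta)n$, whose empirical measures are within $2\theta$ of $\nu_i$. The sets $Y^1_j\cap f^{-n_1}(Y^2_k)$ form a horseshoe of time $n_1+n_2$, whose weight is at least the sum of the two weights. Lemma~\ref{measure} with $\theta\to0$ gives
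$$I\left(\frac{\nu_1+\nu_2}2\right)\leq-\frac{F(\nu_1)+F(\nu_2)}2.$$
By its definition and its lower semi-continuity, $I$ is convex.
\end{proof}

\subsection{Uncut continua are small on average}\label{uncut}

For $x,y\in\D$ and a set $C\subset\D$ put
$$d_n(x,y)=\frac1n\sum_{j=0}^n|f^jx-f^jy|,\qquad\diam_nC=\frac1n\sum_{j=0}^n\diam f^j(C).$$
The aim of this subsection is the following substitute for topological exactness.

\begin{prop}\label{small}
Let $X\subset\D$ be a compact attracted set and let $\eta>0$. For all large $n$, every continuum $C\subset X$ such that $f^n(C)$ is not $3\beta_0$-wide satisfies $\diam_nC\leq\eta$.
\end{prop}

Let $E\subset D$ be an uncut set which is not contained in a cut. For each $\gamma\in\mathscr S$, exactly one of the two closed sides of $\gamma$ contains $E$. Let $P(E)$ be the intersection of these closed sides. It is the largest uncut set containing $E$, so that
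\begin{equation}\label{piece}
f^k(P(E))\subset P(f^k(E))
\end{equation}
whenever both are defined. It is a decreasing intersection of retracts of $\D$, hence a continuum. It contains the inside of each Jordan curve that it contains. It also contains each cut not in $\mathscr S$ that it meets in $D$.

We need the local dynamics at a periodic point $q\in\Lambda$. Let $g$ be an iterate of $f$ which fixes $q$ and has positive eigenvalues there. By the reduction theorem \cite{PT}, there are continuous local coordinates at $q$ in which
$$g(s,t)=(\phi(s),t/2),$$
where $\phi$ is increasing and $\{s=0\}$ is the local stable manifold. We claim:
\begin{equation}\label{repel}
\parbox{0.82\textwidth}{if $q$ is a limit of points of $\Lambda$ with $s>0$, then $\phi(s)>s$ for all small $s>0$.}
\end{equation}
Otherwise there are arbitrarily small forward invariant boxes $[0,s_0]\times[-s_0,s_0]$ whose interiors meet $\Lambda$, which contradicts (T). In the situation of \eqref{repel} we call the ray $\Gamma=\bigcup_{n\geq0}g^n((0,s_0]\times\{0\})$, with $s_0$ small, a \emph{branch of $q$}. The same applies to $s<0$. We write $\omega(\Gamma)$ for the limit set of $\Gamma$ at its far end.

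\begin{lemma}\label{periodic}
Let $K\subset\Lambda$ be a non-degenerate continuum which is invariant under some iterate of $f$.
\begin{itemize}
\item[(a)] $K$ contains a periodic point, and every periodic point in $K$ has a branch contained in $K$.
\item[(b)] For each branch $\Gamma\subset K$, the set $\omega(\Gamma)$ is again a non-degenerate periodic continuum.
\item[(c)] $K$ is separated by $\gamma(q)$ for some periodic point $q\in K$.
\item[(d)] $K$ is separated by a member of $\mathscr S$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) By the Cartwright--Littlewood theorem \cite{CL}, an orientation-preserving homeomorphism of the plane has a fixed point in each non-separating invariant continuum. So $K$ contains a periodic point.

Let $q\in K$ be periodic, let $g$ be as above with $g(K)=K$, and take a small non-degenerate continuum $C$ with $q\in C\subset K$. If $C\subset\{s=0\}$, then $K$ contains a whole branch of $W^s(q)$, contrary to (H3). So the coordinate $s$ takes on $C$ all small positive values, say. Then \eqref{repel} applies, and $g^n(C)$ accumulates on every point of $(0,s_0]\times\{0\}$. Hence $K$ contains the branch.

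(b) The set $\omega(\Gamma)$ is a periodic continuum. Suppose it is a single point $q'$. Then a tail of $\Gamma$ lies in the coordinate neighborhood of $q'$, and its points converge to $q'$ under an iterate of $f$. By \eqref{repel} the tail lies in $\{s=0\}$. So $K$ contains a fundamental domain of a branch of $W^s(q')$, and hence that whole branch, contrary to (H3).

(c) Suppose not, and let $g$ be an even iterate with $g(K)=K$. For each fixed point $q\in K$ of $g$, the set $K$ lies in one closed side of $\gamma(q)$. By (a), $K$ contains exactly one branch $\Gamma_q$ of $q$. This branch is $g$-invariant, so the eigenvalues of $g$ at $q$ are positive. Choose the coordinates at $q$ so that $\Gamma_q$ starts in $\{s>0\}$. By \eqref{repel}, the fixed points of $g$ near $q$ lie in $\{s\leq0,\ t=0\}$. In particular $g$ has only finitely many fixed points in $K$.

By (a), (b) and the Cartwright--Littlewood theorem, each $\omega(\Gamma_q)$ contains some $\Gamma_{q'}$, and then it also contains $\omega(\Gamma_{q'})$. By finiteness, some $\Gamma=\Gamma_q$ satisfies $\Gamma\subset\omega(\Gamma)$. We show that this is impossible.

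Join each fixed point $q\in K$ to $\partial\D$ by an arc $\alpha_q$ which starts along $\{s\leq0,\ t=0\}$ and stays on the side of $\gamma(q)$ opposite to $K$. Take an open neighborhood $D'\subset D$ of $K$ with connected complement, so small that all fixed points of $g$ in $D'$ lie on these arcs. The complement of $D'\setminus\bigcup_q\alpha_q$ in the sphere is connected. So the component $D''$ of this open set which contains $\Gamma$ is simply connected, and it contains no fixed point.

Let $U$ be the component of $\mathbb R^2\setminus\operatorname{Fix}(g)$ containing $\Gamma$. Its universal cover is a plane, and $D''$ lifts homeomorphically to it. Let $\widetilde\Gamma$ be the corresponding lift of $\Gamma$, and $\tilde g$ the lift of $g$ which preserves $\widetilde\Gamma$. Then $\tilde g$ preserves orientation and has no fixed point, while $\widetilde\Gamma$ accumulates on each of its own points.

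Let $J$ be a compact fundamental arc of $\widetilde\Gamma$. For each $y\in J$ there is $y'\in J$ such that every neighborhood of $y'$ has a positive iterate meeting any given neighborhood of $y$. Iterating this, we obtain a sequence $y_0,y_1=y_0',y_2=y_1',\dots$ in $J$. Take a small open disc $B$ around a limit point of the sequence, with $\tilde g(B)\cap B=\emptyset$ and with no $y_j$ on $\partial B$. Consider two successive visits of the sequence to $B$, and take very small discs around the points in between. Together with $B$ they form a periodic chain of discs, equal or disjoint, each disjoint from its image and with a positive iterate meeting the next. An orientation-preserving homeomorphism of the plane with such a chain has a fixed point \cite[Proposition~1.3]{Fra}. This is a contradiction.

(d) Suppose $K$ is uncut. It is not contained in a cut, since cuts shrink. Put $P=P(K)$. We show that $\operatorname{int}P$ meets $\Lambda$.

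By (a)--(c), there are branches $\Gamma_0\subset K$ and $\Gamma_1\subset\omega(\Gamma_0)$, and a cut $\gamma=\gamma(q_2)$ through a periodic point which separates $\omega(\Gamma_1)$. So $\gamma$ separates the endpoints of a compact arc $J\subset\Gamma_1$. Suitable backward iterates of $J$ converge within $\Gamma_1$ to its periodic point $q_1$. They are eventually disjoint from $\gamma$, whether or not $q_1=q_2$. By (S), the endpoints of such an iterate are separated by a cut $\gamma'$, and $\gamma'\neq\gamma$.

Both $\gamma$ and $\gamma'$ separate $\omega(\Gamma_0)\subset K$. Hence they do not belong to $\mathscr S$, and they lie in $P$. Moreover, $\Gamma_0$ passes infinitely often from the far side of $\gamma$ to the far side of $\gamma'$. So it contains three disjoint arcs which join $\gamma$ to $\gamma'$ in the region between these cuts. The two outer arcs, with subarcs of $\gamma$ and $\gamma'$, form a Jordan curve in $P$ which encloses points of the middle arc. Thus $\operatorname{int}P$ meets $\Lambda$.

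By \eqref{piece} and (T), $\Lambda$ is covered by finitely many uncut sets. Now take transverse homoclinic points $z_j\to p$ on the horizontal axis, with $z_j\neq p$. The cut through $z_j$ separates a neighborhood of $p$ from points $z_j'\in W^u(p)$ as close as we like to $z_j$. Along a subsequence, any two of the $z_j'$ are separated by a member of $\mathscr S$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{small}]
Suppose the conclusion fails for continua $C_i$ and times $n_i\to\infty$. The continua in $\D$ form a compact space for the Hausdorff distance, on which $f$ acts continuously. Let $\mathbb P$ be a limit of the empirical measures of the orbits $(f^j(C_i))_{j<n_i}$. It is invariant, it is carried by continua in $\Lambda$, and it gives positive mass to the non-degenerate ones.

Fix $\gamma\in\mathscr S$ and $\rho>0$. The continua with points on both sides of $\gamma$ at distance more than $\rho$ from $\gamma$ form an open set. By Lemma~\ref{grow}(b), each of our orbits visits this set a bounded number of times. Hence $\mathbb P$-almost every continuum is uncut. After conditioning, we may assume that almost every continuum is also non-degenerate.

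Lift $\mathbb P$ to an invariant measure on the compact space of pairs $(C,x)$ with $x\in C$. For almost every pair, $C$ is recurrent, and so is not contained in a cut. Also $x$ is regular, and either $x=p$ or $x\notin W^s(p)$. For such a pair choose a rational disc $B\subset D$ which meets $C$ and misses $\gamma(x)$, and a rational point $z\in D$ on the other side of $\gamma(x)$.

Let two pairs $(C,x)$, $(C',x')$ have the same $B$ and $z$. The cuts $\gamma(x)$ and $\gamma(x')$ both separate $z$ from $B$. So either they coincide, or one of them, say $\gamma(x')$, separates the other from $B$. In either case $C$ and $C'$ both meet $\gamma(x')$. They therefore lie in the same closed side of each $\gamma\in\mathscr S$ other than $\gamma(x')$. If $\gamma(x')\in\mathscr S$, the same is true of this cut, because both meet $B$. Hence $P(C)=P(C')$.

So $P(C)$ takes countably many values almost surely, and one value $P$ has positive probability. By Poincar\'e recurrence there are a recurrent $C$ and $k\geq1$ with $P(C)=P(f^k(C))=P$. Then $f^k(P)\subset P$ by \eqref{piece}. The set
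$$K=\Lambda\cap\bigcap_{n\geq0}f^{kn}(P)$$
is the intersection of two continua in $\Omega$, hence connected. It is $f^k$-invariant and uncut, and it contains $C$ because $C$ is recurrent under $f^k$. This contradicts Lemma~\ref{periodic}(d).
\end{proof}

\subsection{A Markov inequality and Yomdin's theorem}\label{markovsec}

For a $C^r$ map $\Theta\colon[0,1]^d\to\mathbb R^2$ put
$$[\Theta]=\max\{1,\|D\Theta\|,\|D^2\Theta\|^{1/2},\dots,\|D^r\Theta\|^{1/r}\},$$
with supremum norms. We use the Landau--Kolmogorov inequality on the cube: for $1\leq s\leq r$ and $d\leq4$,
\begin{equation}\label{LK}
\|D^su\|\leq K_r\bigl(\|u\|+\|u\|^{1-s/r}\|D^ru\|^{s/r}\bigr),
\end{equation}
where $K_r\geq1$ depends only on $r$.

Markov's inequality says that a bounded polynomial of small degree has a small derivative. The next lemma says that iterates behave like polynomials of sub-exponential degree while their images are small on average. The domain is not subdivided.

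\begin{lemma}\label{markov}
For every $\epsilon>0$ and every sufficiently large $r$, there are $\eta>0$ and $n_0$ with the following property. Let $g=f$ or $f^{-1}$, $d\leq4$ and $n\geq n_0$. Let $\Theta$ be a $C^r$ map on $[0,1]^d$ whose image $Z$ satisfies $g^j(Z)\subset\D$ for $0\leq j\leq n$, and $\sum_{j=0}^n\diam g^j(Z)\leq\eta n$. Then
$$[g^n\circ\Theta]\leq e^{\epsilon n}[\Theta].$$
\end{lemma}
\begin{proof}
Let $r\geq4L_0/\epsilon$, and fix $\ell$ with $4K_r\leq e^{\epsilon\ell/4}$. For small $\beta>0$ put $\Theta_j=g^{j\ell}\circ\Theta$ and $M_j=[\beta^{-1}\Theta_j]$, so that $\|D^s\Theta_j\|\leq\beta M_j^s$. Apply the chain rule to $g^\ell\circ\Theta_j$. All terms but one contain at least two derivatives of $\Theta_j$. So, if $\beta$ is small in terms of $\ell$ and $r$,
$$\|D^s\Theta_{j+1}\|\leq\bigl(e^{L_0\ell}\beta+O(\beta^2)\bigr)M_j^s\leq2e^{L_0\ell}\beta M_j^s\qquad(1\leq s\leq r).$$
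Hence $M_{j+1}\leq2e^{L_0\ell}M_j$ in all cases. If the image of $\Theta_{j+1}$ has diameter at most $\beta$, then \eqref{LK}, applied to $\beta^{-1}(\Theta_{j+1}-\Theta_{j+1}(0))$, gives the better bound
$$M_{j+1}\leq2K_r(2e^{L_0\ell})^{1/r}M_j\leq e^{\epsilon\ell/2}M_j.$$
The diameter exceeds $\beta$ for at most $\eta n/\beta$ indices. So for $j=\lfloor n/\ell\rfloor$,
$$M_j\leq e^{\epsilon n/2}(2e^{L_0\ell})^{\eta n/\beta}\beta^{-1}[\Theta].$$
The remaining iterates cost a constant factor. It suffices to take $\eta$ small.
\end{proof}

\begin{lemma}\label{yomdin}
For every $\epsilon>0$ and every sufficiently large $r$, there are $\eta>0$ and $n_0$ with the following property. Let $d\leq2$, $n\geq n_0$, $x\in\D$ and $[\Theta]=1$. The set of $u\in[0,1]^d$ with $\Theta(u)\in\D$ and $d_n(\Theta(u),x)\leq\eta$ is covered by the images of at most $e^{\epsilon n}$ maps $\psi\colon[0,1]^d\to[0,1]^d$ of class $C^r$ such that
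\begin{equation}\label{chart}
\|D^s(f^j\circ\Theta\circ\psi)\|\leq1/n\qquad(0\leq j\leq n,\ 1\leq s\leq r).
\end{equation}
\end{lemma}
\begin{proof}
Yomdin's reparametrization theorem \cite{Yom,Gro,Buz} gives such a covering for Bowen balls of a small radius $\eta_0=\eta_0(r,\epsilon)$, with the bound $1$ in \eqref{chart} and with at most ${\rm const}\cdot e^{(dL_0/r+\epsilon/4)n}$ maps. Subdividing the cubes gives the bound $1/n$ at a polynomial cost.

If $d_n(y,x)\leq\eta$, the orbits of $x$ and $y$ are more than $\eta_0/2$ apart at no more than $2\eta n/\eta_0$ times. Specify these times, and the position of the orbit of $y$ at each of them up to $\eta_0/2$. This covers the $d_n$-ball by $e^{\epsilon n/4}$ Bowen balls of radius $\eta_0$, provided $\eta$ is small.
\end{proof}

\subsection{Construction of horseshoes}\label{construction}

\begin{proof}[Proof of Lemma~\ref{horse}]
It suffices to prove the lemma for small $\theta$, with $O(\theta)$ in place of $\theta$. We choose $\epsilon$ much smaller than $\theta$, then $r$ large, then $\eta<\epsilon$ so that Lemmas~\ref{markov} and~\ref{yomdin} hold, and finally $n$ large. Constants implied in $O(\theta n)$ and $O(\epsilon n)$ depend only on $f$, $\Delta$, $V_0$ and $L$.

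Fix $\rho<\operatorname{dist}(V_0,\partial\Delta)$ such that the closed $\rho$-neighborhood $X_0$ of $\Delta$ is attracted and lies in $f(\D)$. By Proposition~\ref{small},
\begin{equation}\label{mean}
\parbox{0.82\textwidth}{if $C\subset X_0\cup\Delta_1$ is a continuum, $j\geq n$, and $f^j(C)$ is not $3\beta_0$-wide, then $\diam_jC\leq\eta/20$.}
\end{equation}

\medskip\noindent{\it Step 1: charts which account for the area of $A$.}
Call $\Theta\colon[0,1]^2\to\mathbb R^2$ a \emph{chart} if $\|D^s(f^j\circ\Theta)\|\leq1/n$ for $0\leq j\leq n$ and $1\leq s\leq r$. For $x\in A$, let $v(x)\in[0,1]$ be the supremum of $\|\det D\Theta\|$ over the charts whose image contains $x$. By Lemma~\ref{yomdin}, a subset of $A$ which lies in a $d_n$-ball of radius $\eta$, and on which $v\leq v_0$, has outer area at most $e^{O(\epsilon n)}v_0$.

An $\eta$-separated set for $d_n$ has at most $e^{O(n)}$ points. So there is a constant $L'$ such that the points with $v\leq e^{-L'n}$ have outer area at most $\lambda(A)/2$. Divide the other points into $O(n)$ classes according to the dyadic size of $v$. Take a class of largest outer area, and a maximal $\eta$-separated subset $x_1,\dots,x_N$ of it. Each $x_a$ lies in the image of a chart $\Theta_a$ with $\|\det D\Theta_a\|\geq v_1$, where $v_1\geq e^{-L'n}/4$ and $Nv_1\geq e^{-O(\epsilon n)}\lambda(A)$.

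The function $J=\det D\Theta_a$ has bounded derivatives up to order $r-1$. By \eqref{LK}, $\|DJ\|\leq{\rm const}\cdot\|J\|^{1-1/(r-1)}$. Since $r$ is large, $|J|\geq v_1/2$ on a square of side $e^{-\epsilon n}$. Restrict $\Theta_a$ to this square and rescale. We obtain charts, still denoted $\Theta_a$, and a number $v\geq e^{-O(n)}$ such that
\begin{equation}\label{count}
|\det D\Theta_a|\geq v\ \text{ everywhere},\qquad Nv\geq e^{-O(\epsilon n)}\lambda(A).
\end{equation}
The orbits of the points of the image of $\Theta_a$ stay within $2/n$ of the orbit of $x_a$ up to time $n$. In Steps 2--5 we fix $a$ and write $\Theta=\Theta_a$.

\medskip\noindent{\it Step 2: stretching backward.}
We translate the chart at time $n$ and pull back. Put
$$\Phi(u,w)=f^{-n}\bigl(f^n(\Theta(u))+w\bigr),\qquad u\in[0,1]^2,\ w\in[-\tau,\tau]^2.$$
Let $\tau>0$ be the largest number for which the image $Z$ of $\Phi$ lies in $X_0$. Then $Z$ meets $\partial X_0$. Since $4\tau^2\leq\lambda(f^n(X_0))$, the diameter of $f^n(Z)$ tends to $0$ as $n\to\infty$. By \eqref{mean}, $\diam_nZ\leq\eta/20$.

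Lemma~\ref{markov} for $f^{-1}$, with the variable $w$ rescaled to the unit square, gives $\|D_u\Phi\|\leq e^{\epsilon n}$. The function $\log|\det Df|$ is Lipschitz, so $|\det Df^n|$ varies on $Z$ by a factor at most $e^{O(\epsilon n)}$. Hence $|\det D_u\Phi|\geq e^{-O(\epsilon n)}v$, and
\begin{equation}\label{inverse}
\|(D_u\Phi)^{-1}\|\leq e^{O(\epsilon n)}/v.
\end{equation}

Let $\Phi(u_1,w_1)\in\partial X_0$. Choose $u_0$ within $2e^{-2\epsilon n}$ of $u_1$ and at distance at least $e^{-2\epsilon n}$ from the boundary of the square. Consider the arc
$$\sigma_0(t)=\Phi(u_0,tw_1),\qquad t\in[0,1].$$
It starts within $o(1)$ of $V_0$, it ends within $o(1)$ of $\partial X_0$, and $f^n\circ\sigma_0$ is affine. By \eqref{inverse} and path lifting,
\begin{equation}\label{thick}
Z\text{ contains the }e^{-O(\epsilon n)}v\text{-neighborhood of }\sigma_0.
\end{equation}

Fix thin tubes along the sides of $\Delta$, slightly longer than the sides, lying within $\rho/2$ of $\partial\Delta$, and such that consecutive tubes cross each other at the corners. They do not depend on $n$. The arc $\sigma_0$ traverses one of them. Otherwise (P) gives a path along each tube avoiding $\sigma_0$. Consecutive paths meet, and they form a loop homotopic to $\partial\Delta$ near $\partial\Delta$, which has different winding numbers about the endpoints of $\sigma_0$.

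The traversed tube is not a stable one, by Lemma~\ref{grow}(a), because $f^n(Z)$ is small. So $\sigma_0$ traverses an unstable tube.

\medskip\noindent{\it Step 3: returning to $Q$.}
Put $m=\lceil\theta n\rceil$, $k=\lceil(c_0+1)m/\log\kappa\rceil$ and $n_1=n+k\leq2n$. Pull $\sigma_0$ back along $W^u(p)$. We find a subarc whose image under $f^{-k}$ lies in $Q$, joins the bottom to the top, and stays within $O(\kappa^{-k})$ of the vertical axis. Apart from a bounded number, the intermediate images $f^{-j}$ of this subarc lie in $Q$ and have diameter $O(\kappa^{-j}+\kappa^{j-k})$.

Parametrize the image by $\sigma\colon[0,1]\to Q$ so that $f^{n_1}\circ\sigma$ is affine. Then $\diam_{n_1}\sigma\leq\eta/10$, and Lemma~\ref{markov} for $f^{-1}$ gives
\begin{equation}\label{sigma}
[\sigma]\leq e^{O(\epsilon n)}.
\end{equation}

Let $S_1,\dots,S_{2^{m-2}}$ be the strips of generation $m$ inside the second lowest strip of generation $2$, numbered from bottom to top. For each $i=2,5,8,\dots$ smaller than $2^{m-2}$, choose a parameter interval $J_i$ such that $\sigma(J_i)$ joins $S_{i-1}$ to $S_{i+1}$ and otherwise lies between them. These intervals are disjoint, and there are at least $2^{m-4}$ of them.

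\medskip\noindent{\it Step 4: stretching forward.}
Let $\tau_i$ be the least number such that the image under $f^{n_1}$ of
$$R_i=\sigma(J_i)+[-\tau_i,\tau_i]^2$$
is $2\beta_0$-wide. We have
\begin{equation}\label{tau}
e^{-O(\theta n)}v\leq\tau_i\leq O(\kappa^{-k}).
\end{equation}
Indeed, by \eqref{thick}, a neighborhood of $\sigma$ of radius $e^{-L_0k-O(\epsilon n)}v$ is mapped by $f^k$ into $Z$, and $f^n(Z)$ is small. This gives the first inequality. For the second, a square of size $O(\kappa^{-k})$ around a point of $\sigma$ contains a coordinate segment $[-\kappa^{-k},\kappa^{-k}]\times\{t\}$. The image of this segment under $f^k$, and hence under $f^{n_1}$, contains a horizontal continuum.

By the choice of $k$, the number $\tau_i$ is much smaller than the distance between strips of generation $m$. Also $R_i\subset\Delta_1$. By the minimality of $\tau_i$, the set $f^{n_1}(R_i)$ is not $3\beta_0$-wide, so $\diam_{n_1}R_i\leq\eta/20$ by \eqref{mean}.

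Apply Lemma~\ref{markov} to $(t,w)\mapsto\sigma(t)+w$ on $J_i\times[-\tau_i,\tau_i]^2$, rescaled to the unit cube. By \eqref{sigma}, the derivative in $w$ gives
\begin{equation}\label{deriv}
\|Df^{n_1}\|\leq M/\tau_i\ \text{ on }R_i,\qquad\text{where }M=e^{O(\epsilon n)}.
\end{equation}

Call $i$ \emph{bad} if $\diam f^{n_1}(\sigma(J_i)+w)\geq\beta_0$ for some $w\in[-\tau_i,\tau_i]^2$, and \emph{good} otherwise. We claim that there are at most $e^{O(\epsilon n)}$ bad indices.

By \eqref{tau}, the numbers $\tau_i$ lie in $O(n)$ dyadic ranges, so it suffices to count the bad $i$ with $\tau/2<\tau_i\leq\tau$ for a given $\tau$. For each such $i$, \eqref{deriv} shows that $f^{n_1}(\sigma(J_i)+w)$ has length at least $\beta_0/2$ for all $w$ in a subset of $[-\tau_i,\tau_i]^2$ of area at least ${\rm const}\cdot\tau^2/M^2$.

On the other hand, fix $w$. All the sets $R_i$ lie in the $d_{n_1}$-ball of radius $\eta$ about $\sigma(0)$. Cut the curve $\sigma+w$ into $\lceil[\sigma]\rceil$ pieces and apply Lemma~\ref{yomdin} to each. The image under $f^{n_1}$ of the part of the curve inside that ball has length at most $e^{O(\epsilon n)}$. The intervals $J_i$ are disjoint, so this $w$ belongs to at most $e^{O(\epsilon n)}$ of the above subsets. Integrating over $w\in[-\tau,\tau]^2$ proves the claim.

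Since $\epsilon$ is much smaller than $\theta$, there are at least two good indices.

\medskip\noindent{\it Step 5: the covering property.}
Let $i$ be good. The set $f^{n_1}(R_i)$ is $2\beta_0$-wide, so there are $w_-,w_+\in[-\tau_i,\tau_i]^2$ such that the two arcs $f^{n_1}(\sigma(J_i)+w_\pm)$ lie on opposite sides of $\gamma(p)$, at distance at least $\beta_0$ from it. Define
$$\Psi\colon[0,1]\times J_i\to R_i,\qquad\Psi(s,t)=\sigma(t)+(1-s)w_-+sw_+.$$
The map $\Psi$ sends one of the two sides $t={\rm const}$ of its domain below $S_i$, and the other above $S_i$.

Let $C'\subset S_i$ be a horizontal continuum. By (P) in $Q$, every path between these two sides meets $\Psi^{-1}(C')$. By (P) again, $\Psi^{-1}(C')$ contains a continuum joining $s=0$ to $s=1$. Hence $C'\cap R_i$ contains a continuum whose image under $f^{n_1}$ is $\beta_0$-wide. By Lemma~\ref{grow}(b), there is a constant $k_0$ such that $f^{n_1+k_0}(C'\cap R_i)$ contains a horizontal continuum.

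\medskip\noindent{\it Step 6: the horseshoe.}
For each $a=1,\dots,N$ choose two good indices $i$, write $R_{a,i}$ for the corresponding sets, and put
$$Y_{a,i}=\Lambda\cap f^{-m_0m}(S_i\cap R_{a,i}),\qquad n'=m_0m+n_1+k_0=n+O(\theta n).$$
By \eqref{strip} and Step 5, $f^{n'}(C\cap Y_{a,i})$ contains a horizontal continuum for every horizontal continuum $C\subset\Lambda$.

The set $f^k(R_{a,i})$ meets the set $Z$ constructed for $x_a$, and both have $\diam_n$ at most $\eta/10$. Therefore
$$d_n(f^{m_0m+k}y,x_a)<\eta/2\qquad\text{for all }y\in Y_{a,i}.$$
It follows that sets with different $a$ are disjoint, and that $\delta_y^{n'}$ is within $O(\theta)$ of $\delta_{x_a}^n$. The two sets with the same $a$ are disjoint because the strips are. So the $2N$ sets $Y_{a,i}$ form a horseshoe of time $n'$.

By \eqref{tau} and \eqref{deriv}, $\|Df^{n'}\|\leq e^{O(\theta n)}/v$ on these sets. By \eqref{count}, the weight is at least
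$$\log(Nv)-O(\theta n)\geq\log\lambda(A)-O(\theta n).$$
This proves Lemma~\ref{horse}, and with it Theorem A.
\end{proof}

\subsection{H\'enon maps and their minimizers}\label{minimizers}

\begin{proof}[Proof of Theorem B]
Condition (H3) for $0<|b|<1/4$ is due to Crovisier and Pujals \cite[Theorem~2]{CP}. Their argument does not depend on the choice of the disc. The backward Green function, restricted to a typical complex stable manifold, is a non-constant subharmonic function on $\mathbb C$ of order at most $\log2/\log(1/|b|)<1/2$. By Wiman's theorem it is unbounded on every ray, so both real stable branches are unbounded. Thus Theorem A applies.

By compactness, $I_\varphi(\alpha)=\inf\{I(\mu)\colon\int\varphi\,d\mu=\alpha\}$. This function is convex and lower semi-continuous, finite on $[c_\varphi,d_\varphi]$ and infinite elsewhere. So its infima over the interior and over the closure of $J$ agree. The bounds \eqref{low} and \eqref{up} give the stated limit.
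\end{proof}

\begin{proof}[Proof of Theorem C]
The Benedicks--Carleson parameters have $a$ in a compact subinterval of $(1,2)$ close to $2$, and $b$ small in terms of this interval. Choose $\rho>1$ with $1-a\rho^2>-\rho$. Then the rectangle $\D=[-\rho,\rho]\times[-2\rho b,2\rho b]$ is mapped into its interior.

The saddle $p$ in the first quadrant has a transverse homoclinic point, by continuation from $b=0$. Its unstable multiplier is negative, so (H1) holds. Condition (H2) is proved in \cite{BC}. The SRB measure $\mu_*$ is ergodic and has support $\Lambda$ \cite{BY93}, and almost every point of the basin is generic for it \cite{BV}. The orbit of such a point enters the open invariant set $\mathcal O$. So $\mathcal O$ has full area in the basin.

Pesin's entropy formula \cite{LS} gives $F(\mu_*)=0$, and hence $I(\mu_*)=0$. To exclude other minimizers, we first show that for every open $\mathcal G\subset\mathcal M$,
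\begin{equation}\label{srb}
\liminf_{n\to\infty}\frac1n\log\mu_*\{x\colon\delta_x^n\in\mathcal G\}\geq-\inf_{\mathcal G}I.
\end{equation}
Take a measurable partition subordinate to the unstable manifolds. The conditional measures of $\mu_*$ have positive continuous densities with respect to length. So almost every $x$ is an interior point of a compact unstable arc $c\subset\Lambda$, inside its atom, on which the density is bounded below.

For large $j$, the arc $f^j(c)$ contains the Pesin local unstable manifold of $f^jx$. Hence $\diam_nc$ does not tend to $0$. By Proposition~\ref{small} with $X=\Lambda$, some iterate of $c$ is $3\beta_0$-wide. By Lemma~\ref{grow}(b), some iterate $f^k(c)$ meets the sets $U_1$ and $U_2$ of Lemma~\ref{lowlem}. On a set of atoms of positive measure, both $k$ and the lower bound on the density are uniform. Lemma~\ref{lowlem} now gives \eqref{srb}.

Let $\mu\neq\mu_*$. Choose a Lipschitz function $\varphi$ and $\epsilon>0$ such that $\mu$ belongs to
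$$\mathcal G=\left\{\nu\in\mathcal M\colon\int\varphi\,d\nu>\int\varphi\,d\mu_*+\epsilon\right\}.$$
By \cite{BY00} and \cite{MN,RY}, the measure $\mu_*\{x\colon\delta_x^n\in\mathcal G\}$ decays exponentially in $n$. Then \eqref{srb} yields $I(\mu)\geq\inf_{\mathcal G}I>0$.
\end{proof}

\end{document}
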